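# Classical function spaces without a basis: quasianalytic, holomorphic and smooth functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the basis problem for spaces of ultradifferentiable functions. A Roumieu or Beurling class on an open subset of $\mathbb R^d$, defined by a weight function or a weight sequence, has a Schauder basis if and only if it is not quasianalytic. The Roumieu case extends the Domański–Vogt theorem from real analytic functions to all quasianalytic classes. The Beurling case gives classical nuclear Fréchet spaces without a basis. The same method yields a domain of holomorphy $D\subset\mathbb C^3$ and a closed Jordan domain $K\subset\mathbb R^2$ such that $\mathcal O(D)$ and $C^\infty(K)$ have no basis.

## 1. Introduction

### Known results

Grothendieck asked whether every nuclear Fréchet space has a basis. Mityagin and Zobin [MZ] constructed a counterexample. Later examples, including Vogt's space of smooth functions [V2], were also defined for this purpose. Patel [Pa] proposed restriction spaces of $A^\infty$ as natural examples, but see [V3], where such spaces are shown to have bases.

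Outside the metrizable setting, Domański and Vogt [DV] proved that the space $\mathcal A(\Omega)$ of real analytic functions has no basis. Non-quasianalytic classes, in contrast, have sequence space representations [V1].

Less is known about the quasianalytic Roumieu spaces between these two cases. They are ultrabornological [DeV, De]. In the weight function setting they satisfy the dual interpolation estimate for small theta. This was proved by Bonet and Domański [BD] under extra hypotheses and by Debrouwere [De] in general. It generalizes one half of the Domański–Vogt argument. The other half rests on the three-circles inequality, which is not available in general quasianalytic classes.

For a Stein manifold $D$, the space $\mathcal O(D)$ has a basis if $D$ is hyperconvex (see [Z]) or carries no nonconstant bounded plurisubharmonic function [AKT]. For a compact set $K$ that is the closure of its interior, $C^\infty(K)$ has a basis if $K$ admits a continuous linear extension operator (Tidten and Vogt; see [T]). To my knowledge, no space $\mathcal O(D)$ or $C^\infty(K)$ without a basis was known.

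### New results

We use the standard hypotheses on weights, recalled in §3.1. They ensure that the class is stable under differentiation and contains the real analytic functions.

**Theorem A.** *Let $\Omega\subset\mathbb R^d$ be open and nonempty, and let $X$ be one of the spaces*
$$\mathcal E_{\{\omega\}}(\Omega),\quad \mathcal E_{(\omega)}(\Omega),\quad \mathcal E_{\{M\}}(\Omega),\quad \mathcal E_{(M)}(\Omega).$$
*Then $X$ has a Schauder basis if and only if the class is not quasianalytic.*

No convexity, subadditivity or moderate growth is assumed. For example, the Beurling form of Denjoy's class,
$$\Big\{f\in C^\infty(\mathbb R):\ \max_{|x|\le N}|f^{(k)}(x)|^{1/k}=o(k\log k)\ \text{ for every }N\Big\},$$
is a nuclear Fréchet space without a basis.

**Theorem B.** *For every $N\ge3$ there is a domain of holomorphy $D\subset\mathbb C^N$ such that $\mathcal O(D)$ has no Schauder basis.*

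**Theorem C.** *There is a compact set $K\subset\mathbb R^2$, the closure of a Jordan domain with piecewise $C^1$ boundary, such that $C^\infty(K)$ has no Schauder basis.*

We prove more in each case. An *unconditional Schauder frame* of $X$ consists of vectors $e_j\in X$ and functionals $F_j\in X'$ such that $f=\sum_jF_j(f)e_j$ converges unconditionally for every $f$. Uniqueness of the expansion is not required.

**Addendum.** *The quasianalytic spaces of Theorem A and the spaces of Theorems B and C have no unconditional Schauder frame. Hence none is isomorphic to a complemented subspace of a locally convex space with an unconditional Schauder basis.*

All the negative results come from one observation. A basis allows us to take a coefficientwise minimum of two functions. If one function is very regular, the other is very small on a fixed set, and the two are close, then their minimum is both very regular and very small on that set, while remaining close to them. This contradicts a quantitative uniqueness theorem.

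## 2. The minimum of two vectors

By the Dynin–Mityagin theorem, every equicontinuous basis of a nuclear space is absolute [P, 10.2.1]. Thus a Schauder basis of a barrelled nuclear space is an unconditional Schauder frame. Such frames pass to complemented subspaces: apply the projection to the $e_j$. It therefore suffices to rule out frames.

**Lemma 1.** *Let $X$ be a complete barrelled nuclear space with an unconditional Schauder frame. There is a map $(f,g)\mapsto f\wedge g$ from $X\times X$ to $X$ with the following property. For every continuous seminorm $p$ there is a continuous seminorm $\tilde p$ such that, for all $f,g\in X$,*
$$p(f\wedge g)\le\min\{\tilde p(f),\tilde p(g)\},\qquad p(f-f\wedge g)\le\tilde p(f-g).\tag{1}$$

*Proof.* In a nuclear space, unconditionally convergent series converge absolutely [P, 4.2]. Hence
$$\tilde p(f)=\sum_j|F_j(f)|\,p(e_j)$$
is finite. This seminorm is lower semicontinuous, so it is continuous because $X$ is barrelled.

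Put $c_j=F_j(f)$ if $|F_j(f)|\le|F_j(g)|$, and $c_j=F_j(g)$ otherwise. The series $f\wedge g=\sum_jc_je_j$ converges by completeness. Now (1) follows from $|c_j|=\min\{|F_j(f)|,|F_j(g)|\}$ and $|F_j(f)-c_j|\le|F_j(f-g)|$. ∎

Absoluteness of bases is also the starting point of [MZ] and [DV].

## 3. Ultradifferentiable functions

### 3.1. Definitions and standard facts

For a positive sequence $M$, a number $h>0$ and a set $E$, put
$$\|f\|_{E,M,h}=\sup_{\alpha}\sup_{x\in E}\frac{|\partial^\alpha f(x)|}{h^{|\alpha|}M_{|\alpha|}}\in[0,\infty].$$
We consider two kinds of totally ordered families $\mathfrak M$ of sequences.

* **Weight sequences.** Here $\mathfrak M=\{M\}$, where $M$ is log-convex, $M_0=1$ and $M_{k+1}\le C^{k+1}M_k$. We assume $\liminf(M_k/k!)^{1/k}>0$ in the Roumieu case and $(M_k/k!)^{1/k}\to\infty$ in the Beurling case.

* **Weight functions.** Here $\omega$ is continuous, increasing and zero on $[0,1]$, with $\omega(2t)=O(\omega(t))$, $\log t=o(\omega(t))$, and $\omega(e^x)$ convex. We assume $\omega(t)=O(t)$ in the Roumieu case and $\omega(t)=o(t)$ in the Beurling case. The family $\mathfrak M$ consists of the sequences $M_k=\sup_{t\ge1}t^ke^{-\lambda\omega(t)}$, $\lambda>0$.

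The Roumieu space, written with braces, consists of the $f\in C^\infty(\Omega)$ such that for each compact $K\subset\Omega$ we have $\|f\|_{K,M,h}<\infty$ for some $M\in\mathfrak M$ and $h>0$. It carries the topology $\varprojlim_K\varinjlim_{M,h}$. The Beurling space, written with parentheses, is the Fréchet space defined by all these seminorms. For weight functions these are the usual spaces of [BMT]; see [RS, §5].

For $M\in\mathfrak M$, the quotients $\mu_j=M_j/M_{j-1}$ are nondecreasing. Put
$$\kappa=\kappa(M)=\limsup_{j\to\infty} j/\mu_j .$$
Since $\mu_j\ge M_j^{1/j}$, our hypotheses give $\kappa<\infty$, and **$\kappa=0$ in the Beurling case**.

We use the following known facts.

**(F1)** If the class is quasianalytic, then $\sum_j1/\mu_j=\infty$ for every $M\in\mathfrak M$. Otherwise the class contains cutoff functions and partitions of unity. This is the Denjoy–Carleman theorem; see [K, BMT, RS].

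**(F2)** The spaces are complete and nuclear [K, BMT, BD, DeV]. The Beurling spaces are Fréchet, and the quasianalytic Roumieu spaces are ultrabornological on every open set [DeV, De]. So Lemma 1 applies to every quasianalytic space that has a frame.

**(F3)** In the Roumieu case, a bounded set is bounded, for each compact $K$, in some $\|\cdot\|_{K,M,h}$. This holds because the inductive limits involved are (DFS)-spaces.

Finally, the definition of the topology gives the following.

**(F4)** For each continuous seminorm $p$ there is a compact $K\subset\Omega$ such that $p\le C_{M,h}\|\cdot\|_{K,M,h}$. This holds for all $(M,h)$ in the Roumieu case, and for some $(M,h)$ in the Beurling case.

In §§3.2–3.3 we fix $M\in\mathfrak M$ with $\sum1/\mu_j=\infty$ and omit $M$ from the norms. Put
$$S(r,R)=\sum_{r<j\le R}\frac1{\mu_j},\qquad w(t)=\sum_{j\ge1}\log^+\frac t{\mu_j}=\max_{k\ge0}\log\frac{t^k}{M_k}.$$
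Empty sums are zero. For $t=\mu_m$ the maximum is attained at $k=m$. For every $\kappa'>\kappa$ we have $k!\le C\kappa'^kM_k$, and consequently
$$\limsup_{t\to\infty}w(t)/t\le\kappa.\tag{2}$$
Leibniz's rule and $M_jM_k\le M_{j+k}$ give
$$\|fg\|_{E,2h}\le\|f\|_{E,h}\|g\|_{E,h}.\tag{3}$$

### 3.2. Making the tail of a Gaussian much smaller

The next lemma combines cutoffs of finite order with a frequency truncation, a device from Hörmander's work on quasianalytic functionals [H].

**Lemma 2.** *There is an absolute constant $A$ with the following property. Let $0<\delta\le\frac12$ and $h>2\kappa/\delta^3$, and put $f_n(x)=e^{-nx^2}$ on $\mathbb R$. There are integers $R_n\ge n$ and entire functions $g_n$ such that, as $n\to\infty$,*
$$S(n,R_n)\to\frac{h\delta}2,\qquad \|f_n-g_n\|_{\mathbb R,Ah}\to0,\qquad \|g_n\|_{(-\infty,-5\delta],Ah}=O(e^{-R_n}).$$

*Proof.* Let $R=R_n$ be the largest integer with $S(n,R)\le h\delta/2$. It exists because $\sum1/\mu_j=\infty$. Since $1/\mu_j\to0$, we have $S(n,R_n)\to h\delta/2$.

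*A cutoff of order $R$.* Put $a_j=1/\max\{h\mu_j,2n/\delta\}$ for $1\le j\le R$. Then
$$\sum_{j\le R} a_j\le\frac\delta2+\frac{S(n,R)}h\le\delta.$$
Let $\varphi$ be the convolution of $\mathbf 1_{[-4\delta,\infty)}$ with the $R$ functions $(2a_j)^{-1}\mathbf 1_{[-a_j,a_j]}$. Then $\varphi\in C^{R-1}$, with $\varphi=0$ on $(-\infty,-5\delta]$ and $\varphi=1$ on $[-3\delta,\infty)$. Differentiating the first $k$ kernels gives
$$\|\varphi^{(k)}\|_\infty\le\prod_{j\le k}a_j^{-1}\le Wh^kM_k\quad(0\le k\le R),\qquad W=e^{w(2n/(\delta h))}.$$
By (2) and the hypothesis on $h$, we have $W=O(e^{\delta^2n})$.

*An entire cutoff.* Fix a Schwartz function $\Phi$ whose Fourier transform equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put
$$B=\max\{2,\|\Phi\|_1\},\qquad T=eBh\mu_R,\qquad \chi=\varphi*\big(T\Phi(T\,\cdot)\big).$$
The function $\chi$ is entire.

Bohr's inequality states that $\|u\|_\infty\le\frac\pi{2T}\|u'\|_\infty$ for bounded $u$ with spectrum outside $(-T,T)$. Applying it repeatedly and using $M_R\le M_k\mu_R^{R-k}$, we get, for $k<R$,
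$$\|(\varphi-\chi)^{(k)}\|_\infty\le(B/T)^{R-k}\,2BWh^RM_R\le2BWe^{-R}(eh)^kM_k.$$
For $k\ge R$, Bernstein's inequality and $M_R\mu_R^{k-R}\le M_k$ give
$$\|\chi^{(k)}\|_\infty\le(2T)^{k-R}BWh^RM_R\le BWe^{-R}(2eBh)^kM_k.$$
With $h'=2eBh$, it follows that
$$\|\chi\|_{\mathbb R,h'}=O(e^{\delta^2n}),\qquad
\|\chi\|_{(-\infty,-5\delta],h'}+\|1-\chi\|_{[-3\delta,\infty),h'}=O(e^{\delta^2n-R}).$$

*Conclusion.* Since $h\delta>\kappa$, we have $k!\delta^{-k}\le Ch^kM_k$. Cauchy's estimates on discs of radius $\delta$ therefore give
$$\|f_n\|_{\mathbb R,h'}=O(e^{\delta^2n}),\qquad\|f_n\|_{(-\infty,-3\delta],h'}=O(e^{-3\delta^2n}).$$
Take $g_n=\chi f_n$ and $A=4eB$, and apply (3).

The norm of $f_n-g_n$ is $O(e^{-2\delta^2n})$ on $(-\infty,-3\delta]$. On $[-3\delta,\infty)$ it is $O(e^{2\delta^2n-R})=O(e^{-n/2})$. The norm of $g_n$ on $(-\infty,-5\delta]$ is $O(e^{-2\delta^2n-R})$. ∎

### 3.3. Propagation of smallness

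The second step of the next proof is Bang's argument [B]; see also [NSV].

**Lemma 3.** *Let $K\subset\Omega$ be the union of a cube $Q=y+[-\rho,\rho]^d$ and a polygonal path of $\ell^1$-length $L$ from $y$ to a point $x^0$. Let $h>\kappa/\rho$, and let $R_n\ge n$ be integers. Suppose that $u_n\in C^\infty(\Omega)$ satisfy*
$$u_n(x^0)\to1,\qquad\|u_n\|_{K,h}=O(e^n),\qquad\sup_Q|u_n|=O(e^{-R_n}).$$
*Then*
$$\limsup_{n\to\infty} S(n,R_n)\le C_d\,(hL+\kappa),$$
*where $C_d$ depends only on $d$.*

*Proof.* Fix $\kappa'\in(\kappa,h\rho)$, and put $a=e^3d\,3^d$ and $c=3+d\log3$. Let $n$ be large, $R=R_n$ and $v=e^{-2n}u_n$. Then
$$\|v\|_{K,h}\le1,\qquad|v(x^0)|>e^{-3n},\qquad\sup_Q|v|\le e^{-R}.$$
On $K$ define
$$b(x)=\sup_\alpha\frac{|\partial^\alpha v(x)|}{(ah)^{|\alpha|}M_{|\alpha|}}.$$
The terms of order $k$ are at most $e^{-k}$. In particular, $b$ is continuous.

Let $m$ be the largest integer with $c\kappa'\mu_m\le R$. Then $m\to\infty$ with $n$. By (2) we may assume $m\le\kappa'\mu_m$ and $w(\mu_m)\le\kappa'\mu_m$. Hence
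$$R-w(\mu_m)\ge(c-1)m.\tag{4}$$

*Step 1: $b(y)\le e^{-m}$.* Put $\sigma=m/(ah\mu_m)<\rho$, and let $P$ be the Taylor polynomial of $v$ at $y$ of degree less than $m$. On $y+[-\sigma,\sigma]^d$,
$$|P|\le e^{-R}+\frac{(d\sigma h)^mM_m}{m!}\le e^{-R}+(ed/a)^me^{-w(\mu_m)}.$$
Apply the Bernstein–Walsh inequality in each variable. It shows that on the complex polydisc of radius $\sigma$ about $y$, the same bound holds with an extra factor $(1+\sqrt2)^{dm}\le3^{dm}$.

For $k=|\alpha|<m$ we have $\alpha!\,\sigma^{-k}\le(ah\mu_m)^k$ and $\mu_m^k/M_k\le e^{w(\mu_m)}$. Cauchy's estimates and (4) now give
$$\frac{|\partial^\alpha v(y)|}{(ah)^kM_k}\le3^{dm}\big(e^{w(\mu_m)-R}+(ed/a)^m\big)\le2e^{-2m}\le e^{-m}.$$
The terms of order at least $m$ are also at most $e^{-m}$.

*Step 2: $S(3n,m)\le ahL$.* We may assume $m>3n$. Let $\beta(s)$, $0\le s\le L$, be the value of $b$ along the path, parametrized by $\ell^1$-length. Then $\beta(0)\le e^{-m}$ and $\beta(L)>e^{-3n}$.

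For $3n\le j\le m$, let $s_j$ be the largest $s$ with $\beta(s)\le e^{-j}$. Thus $\beta(s_j)=e^{-j}$ and $s_m<\dots<s_{3n}$. For $s>s_j$, the supremum defining $\beta(s)$ is attained at some $|\alpha|<j$. Each quotient $\partial^\alpha v/((ah)^{|\alpha|}M_{|\alpha|})$ with $|\alpha|<j$ has derivative along the path bounded by $ah\mu_j\beta$. Therefore
$$\beta(s)\le e^{-j}+ah\mu_j\int_{s_j}^s\beta\qquad(s\ge s_j).$$
Gronwall's inequality yields $s_{j-1}-s_j\ge1/(ah\mu_j)$ for $3n<j\le m$. Summing proves the claim.

*Step 3.* We have $S(n,3n)\le2n/\mu_n\le2\kappa'$ and $S(m,R)\le R/\mu_{m+1}\le c\kappa'$. Together with Step 2, this gives
$$S(n,R)\le ahL+(c+2)\kappa'$$
for all large $n$. Take the upper limit in $n$, and then let $\kappa'\downarrow\kappa$. ∎

### 3.4. Proof of Theorem A in the quasianalytic case

Suppose that $X$ has an unconditional Schauder frame. The space over a component of $\Omega$ is complemented in $X$, so we may assume that $\Omega$ is connected. We use the notation of Lemma 1.

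Fix a closed cube $Q\subset\Omega$ of half-side $\rho$, and let $p_0(u)=\sup_Q|u|$. Let $K_1$ be a nonempty compact set associated with $\tilde p_0$ by (F4). Since $\Omega$ is open, it contains a point whose first coordinate exceeds those of all points of $K_1$. After a translation, we may thus assume
$$0\in\Omega,\qquad K_1\subset\{x_1\le-5\delta\},\qquad0<\delta\le\tfrac12.$$
Let $p_1(u)=|u(0)|$. Let $K$ be the union of $Q$ and a polygonal path in $\Omega$ from the centre of $Q$ to $0$, of $\ell^1$-length $L$.

Put $f_n(x)=e^{-nx_1^2}$. The functions $e^{-n}f_n$ are bounded by $1$ for $|\operatorname{Im}x_1|\le1$, so they form a bounded subset of $X$. By (1), the set
$$\mathcal B=\{e^{-n}(f_n\wedge g):n\ge1,\ g\in X\}$$
is bounded too.

We claim that there are $M\in\mathfrak M$ and $h_0,h>0$ such that, with $\kappa=\kappa(M)$:

1. $\mathcal B$ is bounded in $\|\cdot\|_{K,M,h_0}$, and $h_0>\kappa/\rho$;
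2. $\tilde p_0\le C\|\cdot\|_{K_1,M,Ah}$ and $\tilde p_1\le C\|\cdot\|_{\Omega,M,Ah}$ for some $C$, and $h>2\kappa/\delta^3$;
3. $h\delta/2>C_d(h_0L+\kappa)$.

In the **Roumieu case**, use (F3) to choose $M$ and $h_0$ satisfying condition 1. By (F4), every sufficiently large $h$ then satisfies conditions 2 and 3.

In the **Beurling case**, $\kappa=0$. Use (F4) to choose $M$ and $h$ satisfying condition 2. Every sufficiently small $h_0$ then satisfies conditions 1 and 3.

Take $g_n$ and $R_n$ from Lemma 2 for these $M,h,\delta$. Regard $g_n$ as a function of $x_1$. It is entire, so it belongs to $X$. Put $u_n=f_n\wedge g_n$. By (1) and conditions 1 and 2,
$$|u_n(0)-1|\le\tilde p_1(f_n-g_n)\to0,$$
$$\sup_Q|u_n|\le\tilde p_0(g_n)=O(e^{-R_n}),\qquad\|u_n\|_{K,M,h_0}=O(e^n).$$
Lemma 3 now gives
$$h\delta/2=\lim S(n,R_n)\le C_d(h_0L+\kappa),$$
contrary to condition 3. ∎

### 3.5. The non-quasianalytic case

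This direction is known. We recall the argument of [V1] for completeness.

Let $P$ be the space of $\mathbb Z^d$-periodic functions of the class. The exponentials form an absolute basis of $P$, so $Y=P^{\mathbb N}$ has a basis. Write $\Pi$ for periodization.

Choose a locally finite partition of unity $(\varphi_j)$ on $\Omega$ and cutoffs $\psi_j$ equal to $1$ on $\operatorname{supp}\varphi_j$. We take the $\psi_j$ supported in a locally finite family of cubes in $\Omega$ of side less than $1$. The map $f\mapsto(\Pi(\varphi_jf))_j$ has the left inverse $(u_j)\mapsto\sum\psi_ju_j$. So $X$ is complemented in $Y$.

Conversely, choose cutoffs $\varphi,\psi$ with $\Pi\varphi=1$ and $\psi=1$ on $\operatorname{supp}\varphi$. On $P$, the map $u\mapsto\varphi u$ has the left inverse $f\mapsto\Pi(\psi f)$. Transplanting this by homotheties to a locally finite sequence of disjoint cubes in $\Omega$ shows that $Y$ is complemented in $X$.

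Since $Y\cong Y^{\mathbb N}$, Pełczyński's decomposition method gives $X\cong X\times Y\cong Y$. This completes the proof of Theorem A. ∎

## 4. Holomorphic functions: proof of Theorem B

Since $\mathcal O(D)$ is complemented in $\mathcal O(D\times\mathbb C^{N-3})$, it suffices to treat $N=3$. Our building block is a sublevel set of the Green function of a Hénon map. Such sets are examples of Fornæss's "short $\mathbb C^2$" [F]. We prove the properties we need.

### 4.1. The domain

Use the maximum norm $|z|$ on $\mathbb C^2$, and consider the automorphism
$$H(z_1,z_2)=(z_1^2+z_2/2,\ z_1/2),\qquad H^{-1}(w_1,w_2)=(2w_2,\ 2w_1-8w_2^2).$$
It has three elementary properties:

* $1+|H(z)|\le(1+|z|)^2$;
* $H$ maps $\{|z|\le\frac12\}$ into itself;
* $|H^{-1}(w)|\le4|w|$ for $|w|\le\frac14$.

Hence the continuous plurisubharmonic (psh) functions
$$G_n=2^{-n}\log(1+|H^n|)$$
decrease to a psh function $G\ge0$ that vanishes on $\{|z|\le\frac12\}$. The set $Y=\{G<1\}$ is the increasing union of the sets $H^{-n}(\{|w|<e^{2^n}-1\})$. In particular, $Y$ is connected.

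Let $P_n$ be the first coordinate of $H^n$, and let $z^0=(\frac32,0)$. By induction, $H^n(z^0)$ has nonnegative coordinates and $P_n(z^0)=|H^n(z^0)|\ge(3/2)^{2^n}$. Thus
$$\theta:=G(z^0)=\lim2^{-n}\log P_n(z^0)\in[\log\tfrac32,\log\tfrac52]\subset(0,1).$$

For integers $m\ge1$, let
$$a_m(t)=\frac{\sin\pi(t-m)}{\pi(t-m)}.$$
These entire functions tend to zero locally uniformly as $m\to\infty$. Therefore
$$U(t,z)=\sup_{m\ge1}G\big(a_m(t)z\big),\qquad(t,z)\in\mathbb C\times\mathbb C^2,$$
is locally a maximum of finitely many psh functions, and so is psh.

Define **$D$ to be the component of $\{U<1\}$ that contains the line $\mathbb C\times\{0\}$**. It is pseudoconvex, hence a domain of holomorphy. Since $U(m,z)=G(z)$ and $Y$ is connected, $D$ contains $\{m\}\times Y$ for every $m\ge1$.

**Lemma 4.** *If $v$ is psh on $D$, $v\le1$ and $v(0,0)<0$, then $v(m,z^0)<\theta$ for every $m\ge1$.*

*Proof.* By Liouville's theorem for subharmonic functions, $v$ is constant, possibly $-\infty$, on $\mathbb C\times\{0\}$. So $v(m,0)<0$. By upper semicontinuity there are $c>0$ and $0<\rho\le\frac12$ with $v(m,z)\le-c$ for $|z|\le\rho$.

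The function $w\mapsto v(m,H^{-n}w)$ is at most $1$ on $\{|w|<e^{2^n}-1\}$ and at most $-c$ on $\{|w|\le4^{-n}\rho\}$. The three-circles theorem on the complex line through $0$ and $H^n(z^0)$ gives
$$v(m,z^0)\le-c+(1+c)\,\frac{\log\big(4^nP_n(z^0)/\rho\big)}{\log\big(4^n(e^{2^n}-1)/\rho\big)}.$$
As $n\to\infty$, the right side tends to $\theta-c(1-\theta)<\theta$. ∎

### 4.2. There is no frame

Suppose that the nuclear Fréchet space $\mathcal O(D)$ has an unconditional Schauder frame, and apply Lemma 1. For an entire function $f$, write $|f|_r$ for its supremum on the ball of radius $r$ about the origin of $\mathbb C^3$. We make three choices, in this order.

1. Let $p_0$ be the supremum norm on a small closed ball in $D$ about the origin. Choose $r$ with $\tilde p_0(f)\le C|f|_r$ for all entire $f$.
2. Choose $m$ so large that $|a_m(t)z|\le\frac12$ on the ball of radius $2r$.
3. Let $p_1(u)=|u(m,z^0)|$. Choose $s\ge4r$ with $\tilde p_1(f)\le C|f|_s$ for all entire $f$.

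Consider the entire functions
$$f_n(t,z)=P_n\big(a_m(t)z\big).$$
They satisfy $|f_n|_{2r}\le1$ and $2^{-n}\log|f_n(m,z^0)|\to\theta$. The open sets $\{G_n(a_m(t)z)<1\}$ increase with $n$ and cover $D$. Hence, for each compact $K\subset D$,
$$\sup_K|f_n|\le e^{2^n}\quad\text{for all large }n.\tag{5}$$

Expand $f_n=\sum_kf_{n,k}$ in homogeneous polynomials. By Cauchy's estimates, $|f_{n,k}|_{2r}\le1$. Put
$$\varepsilon=\frac{\theta}{2\log(s/(2r))},\qquad g_n=\sum_{k>\varepsilon2^n}f_{n,k}.$$
Summing geometric series gives
$$|g_n|_r\le2\cdot2^{-\varepsilon2^n},\qquad|f_n-g_n|_s\le2e^{\theta2^n/2}.\tag{6}$$

Let $v_n=2^{-n}\log|f_n\wedge g_n|$. By (1) and (5), $\limsup_n\sup_Kv_n\le1$ for every compact $K\subset D$. So the upper semicontinuous regularization $v=(\limsup v_n)^*$ is psh or identically $-\infty$, and $v\le1$.

By (1) and the first estimate in (6), $v(0,0)\le-\varepsilon\log2<0$. By (1) and the second estimate,
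$$|(f_n\wedge g_n)(m,z^0)-f_n(m,z^0)|=O(e^{\theta2^n/2}).$$
Thus $v_n(m,z^0)\to\theta$, and $v(m,z^0)\ge\theta$. This contradicts Lemma 4. ∎

## 5. Smooth functions: proof of Theorem C

### 5.1. The set

Fix $\eta\in C_c^\infty((1,2))$ with $0\le\eta\le1$ and $\eta=1$ on $[\frac54,\frac74]$. Let $(m_n)_{n\ge1}$ be a sequence of integers $\ge2$ in which every integer $\ge2$ occurs infinitely often. Put
$$\delta_n=2^{-n^2},\qquad\gamma_n(x)=\delta_n^{m_n}\,\eta(2^nx)\sin(x/\delta_n),\qquad\gamma=\sum_{n\ge1}\gamma_n.$$
The $\gamma_n$ have disjoint supports, and
$$\|\gamma_n\|_{C^k}\le C_k\,\delta_n^{m_n-k}.\tag{7}$$
In particular, $\gamma\in C^1(\mathbb R)$. Reading $e^{-1/0}$ as $0$, define the oscillating cusp
$$K=\{(x,y):0\le x\le1,\ 0\le y-\gamma(x)\le e^{-1/x}\}.$$
It is the closure of a Jordan domain with piecewise $C^1$ boundary.

The space $C^\infty(K)$ consists of the restrictions to $K$ of smooth functions on $\mathbb R^2$. Since $K$ is the closure of its interior, all derivatives are well defined on $K$, and $C^\infty(K)$ is the space of Whitney jets on $K$. It is a nuclear Fréchet space with the norms
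$$\|u\|_k=\inf\{\|U\|_{C^k([-2,2]^2)}:U\in C^\infty(\mathbb R^2),\ U|_K=u\}.$$

### 5.2. There is no frame

Suppose that there is an unconditional Schauder frame, and apply Lemma 1. Let $p_0(u)=\sup_K|u|$, and choose $q\ge1$ with $\tilde p_0\le C\|\cdot\|_{q-1}$. Let $p_1(u)=\sup_K|\partial_y^qu|$, and choose $m>q$ with $\tilde p_1\le C\|\cdot\|_{m-1}$. Put $k=mq+2$.

From now on, $n\to\infty$ through the indices with $m_n=m$, and $\delta=\delta_n$. Define
$$f_n=\eta(2^nx)\,y^q,\qquad g_n=\eta(2^nx)\,(y-\gamma_n(x))^q.$$
Then $\|f_n\|_l=O(2^{nl})$ for each $l$. By (7),
$$\|f_n-g_n\|_{m-1}=O(2^{nm}\delta)\to0.$$

To estimate $g_n$, take $\zeta\in C_c^\infty(\mathbb R)$ with $\zeta(s)=s^q$ on $[0,1]$, and put $\tau=\exp(-2^{n-1})$. On $K$, the function $g_n$ agrees with
$$\eta(2^nx)\,\tau^q\,\zeta\big((y-\gamma_n(x))/\tau\big).$$
The $\gamma_n$ under consideration are bounded in $C^{q-1}$, so
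$$\|g_n\|_{q-1}=O(2^{nq}\tau)=O(\delta^k).$$

By (1), the functions $u_n=f_n\wedge g_n$ therefore satisfy
$$\sup_K|u_n|=O(\delta^k),\qquad\|u_n\|_k=o(\delta^{-1}),\qquad\sup_K|\partial_y^q(u_n-f_n)|\to0.\tag{8}$$

For large $n$, choose an extension $U_n$ of $u_n$ with $C^k$-norm at most $\delta^{-1}$. Choose also $x_n\in2\pi\delta\mathbb Z$ with $2^n[x_n,x_n+\delta]\subset[\frac54,\frac74]$. Then $(x_n,0)\in K$, and (8) gives
$$\partial_y^qu_n(x_n,0)\to q!.\tag{9}$$

On $[0,1]^2$, put $V_n(s,t)=U_n(x_n+\delta s,\delta^mt)$. Its derivatives of order $k$ are $O(\delta^{k-1})$. The arc $\Gamma=\{(s,\sin s):0\le s\le1\}$ corresponds to part of the graph of $\gamma$, so $V_n=O(\delta^k)$ on $\Gamma$. Hence the Taylor polynomial of $V_n$ at the origin, of degree less than $k$, is $O(\delta^{k-1})$ on $\Gamma$.

The sine function is transcendental. So the supremum over $\Gamma$ is a norm on the finite-dimensional space of polynomials of degree less than $k$. All coefficients of the Taylor polynomial are therefore $O(\delta^{k-1})$. In particular,
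$$\partial_y^qu_n(x_n,0)=\delta^{-mq}\,\partial_t^qV_n(0,0)=O(\delta^{k-1-mq})=O(\delta).$$
This contradicts (9), and proves Theorem C and the remaining case of the Addendum. ∎

Our arguments do not decide whether $\mathcal O(D)$ has a basis for every domain of holomorphy in $\mathbb C$ or $\mathbb C^2$.
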